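\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Schr\"odinger Operators over Towers]
{Lyapunov Exponents and Absolutely Continuous Spectrum for Schr\"odinger Operators over Towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study discrete Schr\"odinger operators whose potential is a H\"older function sampled along the orbits of a tower with integrable height. If the tower contains a fixed point, or comes from a non-invertible map, and the potential is not periodic, then the Lyapunov exponent is positive outside a discrete set of energies. Without such a hypothesis the conclusion fails, even for mixing finite Markov chains. In fact, every aperiodic ergodic system is isomorphic to a bounded potential with an interval of purely absolutely continuous spectrum.
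\end{abstract}
\maketitle

\section{Introduction}

This note concerns Schr\"odinger operators with chaotic potentials. Given an ergodic transformation $f$ of a probability space $(X,\mu)$ and a bounded \emph{sampling function} $v$, one considers the operators
$$
(H_xu)(n)=u(n+1)+u(n-1)+v(f^nx)u(n)
$$
on $\ell^2(\mathbb Z)$ and the \emph{Lyapunov exponent} $L(E)$ of their transfer matrices. By the Ishii--Pastur--Kotani theorem, the absolutely continuous spectrum is the essential closure of the set
$$
\mathcal Z=\{E\in\mathbb R: L(E)=0\}.
$$
One expects $\mathcal Z$ to be very small when $f$ is hyperbolic and $v$ is regular. Chulaevsky and Spencer \cite{CS} and Bourgain and Schlag \cite{BS} proved results of this kind at small coupling. Damanik and Killip \cite{DK} showed that $\mathcal Z$ has measure zero for the doubling map. The work closest to ours is that of Avila, Damanik and Zhang \cite{ADZ}. They proved that $\mathcal Z$ is discrete if $f$ is a subshift of finite type \emph{with a fixed point}, $\mu$ is fully supported and has local product structure, and $v$ is H\"older and not constant. We ask whether uniform hyperbolicity is needed here, and whether the fixed point is. To our knowledge both questions have been open.

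Uniform hyperbolicity is not needed. We treat towers over a countable full shift, assuming only that the height is integrable. We show that every non-isolated point of $\mathcal Z$ lies in a spectral band shared by all periodic orbits (Theorem~\ref{band}). It follows that $\mathcal Z$ is discrete for non-periodic potentials if there is a fixed point, and also, with no fixed point, if the tower comes from a non-invertible map (Theorem~\ref{discrete}). This applies to Collet--Eckmann maps and to hyperbolic equilibrium measures of diffeomorphisms (Section~\ref{smooth}).

The fixed point is needed. Every infinite irreducible subshift of finite type without fixed points carries a non-periodic H\"older potential with an interval of purely absolutely continuous spectrum (Theorem~\ref{sft}). The same construction shows that absolutely continuous spectrum puts no restriction at all on the isomorphism type of an aperiodic ergodic potential (Theorem~\ref{universal}). The Kotani--Last conjecture asserted that such spectrum forces almost periodicity. It was disproved by Avila \cite{Av} and, for Jacobi matrices, by Volberg and Yuditskii \cite{VY}. We know of no earlier discrete Schr\"odinger example with positive entropy or with exponential decay of correlations. Ours can have both.

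Both parts of the paper use inducing. For positivity we induce on a set where the cocycle has holonomies that are holomorphic in the energy, and apply Ledrappier's invariance principle \cite{Le}. The use of such sets goes back to Viana \cite{Vi}. Continuing an identity analytically along a spectral band, and then using the fixed point in an inverse spectral argument, is the strategy of \cite{ADZ}. For the examples we induce on a sequence of potential wells and adjust two parameters per well so that waves pass without reflection.

We do not prove that the discrete exceptional set is finite, and we do not address Anderson localization.

\section{Towers and Potentials}\label{towers}

Let $S$ be a finite or countable set with at least two elements, and let $\sigma$ be the shift on $\Omega=S^{\mathbb Z}$. We write $\omega=(\omega^-,\omega^+)$, where $\omega^-=(\omega_i)_{i<0}$ is the \emph{past} and $\omega^+=(\omega_i)_{i\ge0}$ is the \emph{future}. Given a \emph{height} function $\tau:S\to\mathbb N$, put $\tau(\omega)=\tau(\omega_0)$ and define the \emph{tower}
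$$
X=\{(\omega,j):\omega\in\Omega,\ 0\le j<\tau(\omega)\}.
$$
The map $f$ sends $(\omega,j)$ to $(\omega,j+1)$ if $j+1<\tau(\omega)$, and to $(\sigma\omega,0)$ otherwise.

Fix an ergodic $\sigma$-invariant probability $\nu$, with marginals $\nu^-$ and $\nu^+$ on pasts and futures, and a bounded function $v:X\to\mathbb R$. We assume:
\begin{enumerate}
\item[(T1)] (\emph{product structure}): every letter has positive measure and $\nu$ is equivalent to $\nu^-\times\nu^+$;
\item[(T2)] (\emph{integrable height}): $\int\tau\,d\nu<\infty$;
\item[(T3)] (\emph{H\"older continuity}): there are $C_0>0$ and $0<\theta<1$ such that $|v(\omega,j)-v(\omega',j)|\le C_0\theta^n$ whenever $\omega_i=\omega_i'$ for $|i|\le n$.
\end{enumerate}
By (T2), $\nu$ lifts to an ergodic $f$-invariant probability $\mu$ on $X$. Let $Y^-$ and $Y^+$ be sets of pasts and futures of positive measure, and let $w$ be a finite word. By (T1) and induction on the length of $w$,
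\begin{equation}\label{positive}
\nu(Y^-wY^+)>0,
\end{equation}
where $Y^-wY^+$ denotes the set of concatenations. In particular, $\nu$ has full support.

Put $V_\omega(n)=v(f^n(\omega,0))$ and let $H_\omega$ be the operator with this potential. Then $V_\omega$ depends continuously on $\omega$ in the topology of pointwise convergence. The \emph{induced cocycle} is
$$
A_E(\omega)=T_{\tau(\omega)-1}\cdots T_0,\qquad
T_j=\begin{pmatrix}E-v(\omega,j)&-1\\1&0\end{pmatrix},
$$
and $A^n_E$ denotes its $n$-th iterate over $\sigma$. By the ergodic theorem,
$$
\lim_{n\to\infty}\frac1n\log\|A_E^n(\omega)\|=L(E)\int\tau\,d\nu
\quad\text{for $\nu$-a.e. }\omega.
$$
The spectrum of $H_\omega$ is almost surely a fixed set $\Sigma$, and $\mathcal Z\subset\Sigma$ (see \cite{DF} for this and other standard facts).

For a word $w$, let $w^\infty$ be the periodic sequence with a copy of $w$ beginning at position $0$. Let $V_w$ be its potential, $M_w(E)$ the transfer matrix over one copy of $w$, and $\Delta_w=\tr M_w$. The corresponding spectrum
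$$
\Sigma_w=\{E\in\mathbb R:|\Delta_w(E)|\le2\}
$$
is a finite union of non-degenerate closed intervals. We call an interval a \emph{common band} if it is a connected component of $\Sigma_w$ for every word $w$.

For a bounded potential and $\im E>0$, let $u_\pm$ be the solutions of $Hu=Eu$ that are square summable at $\pm\infty$, and put $z_\pm(E)=u_\pm(0)/u_\pm(-1)$. The potential is \emph{reflectionless} on an interval $I$ if
$$
z_+(E+i0)=\overline{z_-(E+i0)}\notin\mathbb R\quad\text{for a.e. }E\in I.
$$
In that case $I$ is contained in the spectrum.

\begin{proposition}[Kotani \cite{Ko}; see also \cite{Si1}, \cite{Re}]\label{kotani}
If $\mathcal Z$ contains an interval $I$, then every potential in the topological support of the potential process is reflectionless on $I$. Two bounded potentials that are reflectionless on $I$ and agree for $n\ge0$ are equal.
\end{proposition}

Since $\nu$ has full support, the first statement applies to $V_\omega$ for every $\omega\in\Omega$.

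\section{Zero Exponents for the Induced Cocycle}

We shall use the invariance principle in the following form.

\begin{proposition}[Ledrappier \cite{Le}; see also \cite{AV}]\label{ledrappier}
Let $F$ be an invertible measure preserving transformation of a Lebesgue probability space. Let $\mathcal B$ be a $\sigma$-algebra such that $F^{-1}\mathcal B\subset\mathcal B$ and the $\sigma$-algebras $F^n\mathcal B$ generate. Let $B$ be a $\mathcal B$-measurable $SL(2,\mathbb R)$-cocycle with $\log\|B\|$ integrable and with zero exponents almost everywhere. Then every measurable family of probabilities $m_x$ on the projective line satisfying $B(x)m_x=m_{Fx}$ is $\mathcal B$-measurable mod $0$.
\end{proposition}

By compactness of the projective line, every measurable cocycle over an invertible base admits such an invariant family. The aim of this section is the following statement.

\begin{theorem}\label{interval}
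Assume (T1)--(T3). If $E_0$ is a non-isolated point of $\mathcal Z$, then every neighborhood of $E_0$ contains an interval contained in $\mathcal Z$.
\end{theorem}

Choose $c\ge1$ so that all one-step matrices have norm at most $e^c$ for complex $E$ with $|E-E_0|<1$.

\begin{lemma}\label{blocks}
For every $\varepsilon>0$ there exist $N$ and an arbitrarily small complex disc $U$ centered at $E_0$ such that
$$
\int\log\sup\bigl\{\|A_E^N(\omega')\|:E\in U,\ \omega'_i=\omega_i\text{ for }0\le i<N\bigr\}\,d\nu(\omega)<\varepsilon N.
$$
\end{lemma}

\begin{proof}
Since $L(E_0)=0$, there is $m$ with $\int\log\|A^m_{E_0}\|\,d\nu<\varepsilon m/2$. Let $G(\omega)$ be the supremum of $\log\|A_E^m(\omega')\|$ over all $E\in U$ and all $\omega'$ that agree with $\omega$ on $[-k,m+k)$. By (T2), (T3) and dominated convergence, $\int G\,d\nu<\varepsilon m/2$ if $k$ is large and $U$ is small. For $N=jm+2k$, submultiplicativity bounds the integral in the lemma by $j\int G\,d\nu+2kc\int\tau\,d\nu$. This is less than $\varepsilon N$ for large $j$.
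\end{proof}

\begin{proof}[Proof of Theorem~\ref{interval}]
\emph{Step 1: a good set.} Apply Lemma~\ref{blocks} with $\varepsilon=|\log\theta|/200$ and put $\beta=N|\log\theta|$. For the rest of the proof we regard words of length $N$ as letters, and write $\sigma$, $A_E$, $\tau$ for $\sigma^N$, $A_E^N$ and the height of such a word. Then (T3) holds with $e^{-\beta}$ in place of $\theta$. For a letter $a$ put
$$
\gamma(a)=\log\sup\{\|A_E(\omega)\|:E\in U,\ \omega_0=a\}+2c\max(\tau(a)-R,0),
$$
with $R$ so large that $\int\gamma(\omega_0)\,d\nu<\beta/100$. If $E\in U$ and $\omega_i=\omega'_i$ for $|i|\le n$, then
\begin{equation}\label{bounds}
\|A_E(\omega)^{\pm1}\|\le e^{\gamma(\omega_0)},\qquad
\|A_E(\omega)-A_E(\omega')\|\le Ce^{\gamma(\omega_0)-\beta n}.
\end{equation}
Indeed, the last difference is at most $C_0e^{2c\tau(\omega)}e^{-\beta n}$.

Call a word \emph{light} if the average of $\gamma$ over its letters is at most $\beta/10$. Let $\Lambda^+$ be the set of futures all of whose initial words are light, and $\Lambda^-$ the set of pasts all of whose final words are light. Put $\Lambda=\Lambda^-\times\Lambda^+$. The maximal inequality gives $\nu(\Lambda)\ge4/5$.

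Let $F=\sigma^r$ be the first return map to $\Lambda$. For $\omega\in\Lambda$ and $n>0$, we have $\sigma^n\omega\in\Lambda$ exactly when $(\sigma^n\omega)^+\in\Lambda^+$ and all final subwords of $\omega_0\dots\omega_{n-1}$ are light. Hence $r(\omega)$ depends only on $\omega^+$. In the same way the backward return time depends only on $\omega^-$.

\emph{Step 2: holonomies.} For $\omega,\omega'\in\Lambda$ with the same future put
$$
H^s_E(\omega,\omega')=\lim_{n\to\infty}A^n_E(\omega')^{-1}A^n_E(\omega).
$$
By \eqref{bounds}, the difference between the terms with indices $n+1$ and $n$ has norm at most
$$
C\exp\Bigl(2\sum_{i=0}^n\gamma(\omega_i)-\beta n\Bigr)\le C'e^{-4\beta n/5}.
$$
So the convergence is uniform. The matrices $H^s_E$ have determinant one, are uniformly bounded, are continuous in $(\omega,\omega')$ and holomorphic in $E\in U$, and are real for real $E$. Writing $B_E(\omega)=A_E^{r(\omega)}(\omega)$ and omitting $E$, we have
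\begin{gather*}
H^s(\omega',\omega'')H^s(\omega,\omega')=H^s(\omega,\omega''),\\
B(\omega')H^s(\omega,\omega')=H^s(F\omega,F\omega')B(\omega).
\end{gather*}
Letting $n\to-\infty$ instead, we obtain holonomies $H^u_E$ with the corresponding properties for points of $\Lambda$ with the same past.

\emph{Step 3: invariant measures.} Let $E\in\mathcal Z\cap U$. Then $B$ has zero exponents, and $\log\|B\|$ is integrable by (T2) and Kac's formula. Take an invariant family $m_\omega$ for $B$. Fix any past in $\Lambda^-$ and let $\pi\omega$ be obtained by substituting it for $\omega^-$. The conjugate cocycle
$$
H^s(F\omega,\pi F\omega)B(\omega)H^s(\pi\omega,\omega)
=H^s(F\pi\omega,\pi F\omega)B(\pi\omega)
$$
depends only on $\omega^+$. By Step 1, the $\sigma$-algebra of futures satisfies the hypotheses of Proposition~\ref{ledrappier}. Therefore $H^s(\omega,\pi\omega)m_\omega$ depends almost surely only on $\omega^+$. The same argument applies to $F^{-1}$ and $H^u$. Thus, on a subset of $\Lambda$ of full measure, the family $m_\omega$ is invariant under both holonomies.

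Choose distinct $E_n\in\mathcal Z\cap U$ with $E_n\to E_0$, and intersect the corresponding sets of full measure. By (T1) and Fubini's theorem, this intersection contains a point $p$ together with $(p^-,\omega^+)$ for almost every $\omega^+\in\Lambda^+$. For $\omega\in\Lambda$ put
$$
Q_E(\omega)=H_E^s\bigl((p^-,\omega^+),\omega\bigr)\,H^u_E\bigl(p,(p^-,\omega^+)\bigr).
$$
Let $m^{(n)}$ be the measure $m_p$ at the energy $E_n$. At this energy, $m_\omega=Q_{E_n}(\omega)m^{(n)}$ almost everywhere.

Let $\Gamma$ be the group of holomorphic maps $g:U\to SL(2,\mathbb C)$ that are real on $U\cap\mathbb R$ and such that $g(E_n)$ preserves $m^{(n)}$ for every $n$. For almost every $\omega\in\Lambda$ and every $k$ with $\sigma^k\omega\in\Lambda$, the map
\begin{equation}\label{loop}
E\mapsto Q_E(\sigma^k\omega)^{-1}A_E^k(\omega)Q_E(\omega)
\end{equation}
belongs to $\Gamma$.

By Furstenberg's lemma, a subgroup of $SL(2,\mathbb R)$ that preserves a probability on the projective line is relatively compact or preserves a set of one or two lines. In each case the squares of its elements have a common eigenvector in $\mathbb C^2$. Two matrices in $SL(2,\mathbb C)$ have a common eigenvector exactly when their commutator has trace $2$. The identity theorem now gives
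\begin{equation}\label{comm}
\tr\bigl(g^2h^2g^{-2}h^{-2}\bigr)=2\quad\text{on }U,\qquad\text{for all }g,h\in\Gamma.
\end{equation}

\emph{Step 4: an elliptic element.} Take $\omega\in\Lambda$ that returns to $\Lambda$ infinitely often in both directions and for which $H_\omega$ has spectrum $\Sigma$. Repeating periodically the word between a distant past return and a distant future return, we obtain sequences that converge to $\omega$. Their operators converge strongly to $H_\omega$. Since $E_0\in\Sigma$, one of these words, say $w$, has $\Sigma_w\cap U\ne\emptyset$. Hence $0<|\Delta_w|<2$ on some interval $I\subset U$.

Let $k$ be the number of letters of $w$. All initial and final subwords of $w$ are light. So $w^\infty$ and the sets $\Lambda^-w^j.w^j\Lambda^+$, where the dot marks the origin, lie in $\Lambda\cap\sigma^{-k}\Lambda$. These sets have positive measure by \eqref{positive} and shrink to $w^\infty$. By continuity, \eqref{loop} belongs to $\Gamma$ also for $\omega=w^\infty$. We obtain $g\in\Gamma$ with $\tr g=\Delta_w$.

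Fix $E\in I$. Then $g(E)^2$ is elliptic and has a unique fixed point $z$ in the upper half-plane. For $h\in\Gamma$, formula \eqref{comm} applied to $g$ and $hgh^{-1}$ shows that $g^2$ and $hg^2h^{-1}$ have a common eigenvector at $E$. This forces $h(E)z=z$. Thus all the matrices \eqref{loop} lie in one compact group. Consequently $\|A_E^k(\omega)\|$ is bounded along the returns to $\Lambda$, and $L(E)=0$. Hence $I\subset\mathcal Z$, and $U$ was arbitrarily small.
\end{proof}

\section{Positivity of the Lyapunov Exponent}

\begin{theorem}\label{band}
Assume (T1)--(T3). Then every non-isolated point of $\mathcal Z$ belongs to a common band.
\end{theorem}

\begin{proof}
There are only finitely many common bands, and they are closed. By Theorem~\ref{interval} it is enough to show that an interval $I\subset\mathcal Z$ lies in a common band. Let $w,w'$ be words. By Proposition~\ref{kotani}, $I$ lies in a component $K$ of $\Sigma_w$ and in a component $K'$ of $\Sigma_{w'}$. We show that $K=K'$.

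Consider $\omega=\dots w'w'.ww\dots$. Write $M=M_w$, and let $B_k$ be the transfer matrix of $V_\omega$ over the $k$-th copy of $w$, $k\ge0$. By (T3), $B_k=M+O(\theta^k)$. Let $O$ be the set of complex $E$ at which the spectral radius $\rho$ of $M$ satisfies $\rho^4\theta<1$. It is a neighborhood of $\Sigma_w$. The matrices $P_k=M^{-k}B_{k-1}\cdots B_0$ satisfy
$$
P_{k+1}=\bigl(\mathrm{Id}+M^{-k-1}(B_k-M)M^k\bigr)P_k
=\bigl(\mathrm{Id}+O((k+1)^2\rho^{2k}\theta^k)\bigr)P_k .
$$
So they converge on $O$ to a holomorphic $P$ with $\det P=1$, which is real for real $E$. Put $g=P^{-1}MP$.

For $E\in O$ with $\im E>0$, let $e$ be the contracted eigenvector of $M$. After $k$ copies of $w$, the solution with initial data $P^{-1}e$ has the value
$$
M^kP_kP^{-1}e=M^ke+O(k^3\rho^{3k}\theta^k),
$$
which decays exponentially. Hence $(z_+(E),1)$ is an eigenvector of $g(E)$. The same construction at $-\infty$ gives a holomorphic $g'$, defined near $\Sigma_{w'}$ and conjugate to $M_{w'}$, with eigenvector $(z_-(E),1)$.

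The potential $V_\omega$ is reflectionless on $I$. So for almost every $E\in I$ the real matrices $g(E)$ and $g'(E)$ have the same pair of non-real eigenvectors, and they commute. By analyticity they commute on an open interval containing $K\cap K'$. If $K\ne K'$, this interval contains an energy, just outside $K\cap K'$, at which one of the two matrices is elliptic and the other is hyperbolic. Such matrices do not commute.
\end{proof}

We call $v$ \emph{one-sided} if $v(\omega,j)$ depends only on $\omega^+$ and $j$.

\begin{theorem}\label{discrete}
Assume (T1)--(T3) and one of the following conditions:
\begin{enumerate}
\item[(a)] $v$ is not constant, but $V_w$ is constant for some word $w$;
\item[(b)] $v$ is one-sided, and the potentials $V_\omega$ are not all equal to one periodic sequence.
\end{enumerate}
Then every point of $\mathcal Z$ is isolated. In particular, $\mathcal Z$ is at most countable and there is almost surely no absolutely continuous spectrum.
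\end{theorem}

\begin{proof}
Suppose that $\mathcal Z$ has a non-isolated point.

In case (a) we may subtract a constant and assume that $V_w=0$. By Theorem~\ref{band}, $[-2,2]\subset\Sigma_{w'}$ for every $w'$. Repeating $w'$ if necessary, we may assume that its height $q$ is at least $3$. The monic polynomial $\Delta_{w'}$ of degree $q$ is bounded by $2$ on $[-2,2]$. By the extremal property of Chebyshev polynomials, it coincides with the discriminant of the zero potential of period $q$. Comparing the coefficients of $E^{q-1}$ and $E^{q-2}$ gives
$$
\sum_{0\le i<q}V_{w'}(i)=0,\qquad\sum_{0\le i<j<q}V_{w'}(i)V_{w'}(j)=0.
$$
Hence $V_{w'}=0$. Periodic sequences are dense, so $v=0$, a contradiction.

In case (b), let $w,w'$ be any words and $\omega=\dots w'w'.ww\dots$. Then $V_\omega$ and $V_w$ agree for $n\ge0$. By Theorem~\ref{interval} and Proposition~\ref{kotani} they are equal. On the other hand, $V_\omega(n)-V_{w'}(n)\to0$ as $n\to-\infty$. Since $V_w$ and $V_{w'}$ are periodic, they are equal. By density, all the potentials coincide with $V_w$, again a contradiction.
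\end{proof}

{\bf Remark 1.} The set $\mathcal Z$ need not be empty. In the random dimer model one has $S=\{-1/2,1/2\}$, $\tau=2$, $v(\omega,j)=\omega_0$ and a Bernoulli measure $\nu$. At $E=\pm1/2$ one of the two matrices $A_E$ is $-\mathrm{Id}$ and the other is elliptic, so $L(E)=0$.

\section{Potentials with Absolutely Continuous Spectrum}

We now show that common bands do occur. A \emph{cell} is either the symbol $*$, called \emph{short} and given length $2$, or a number $s\in[1,2]$, called \emph{long} and given length $3$. On the set $\mathcal C$ of cells put $d(s,s')=|s-s'|$ and $d(*,s)=1$. A sequence $\xi\in\mathcal C^{\mathbb Z}$ divides $\mathbb Z$ into consecutive intervals of the corresponding lengths, with the cell $\xi_0$ beginning at $0$. We call the first site of a cell its \emph{well}.

\begin{theorem}\label{construction}
For every sufficiently large $\lambda$ there are a constant $C$ and uniformly bounded potentials $V_\xi$, $\xi\in\mathcal C^{\mathbb Z}$, with the following properties.
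\begin{enumerate}
\item The potential of the shifted sequence is $V_\xi$ shifted by the length of $\xi_0$.
\item One has $|V_\xi|\le1$ at the wells and $V_\xi\le-\lambda/3$ elsewhere. At the second site of a long cell $s$ the value is $-s\lambda$. In particular, $V_\xi$ determines $\xi$.
\item If $\xi_0$ and $\xi'_0$ have the same length, then on this cell
$$
|V_\xi-V_{\xi'}|\le C\sup_k2^{-|k|}d(\xi_k,\xi'_k).
$$
\item For $E=2\lambda^{-2}\cos\vartheta$ with $0<\vartheta<\pi$, all transfer matrices of $V_\xi$ have norm at most $C/\sin\vartheta$.
\end{enumerate}
Consequently the interval $J=[-2\lambda^{-2},2\lambda^{-2}]$ lies in the spectrum of every $V_\xi$, and the spectrum in its interior is purely absolutely continuous.
\end{theorem}

\begin{proof}
The last assertion follows from (4): on an open interval of energies where all solutions are bounded, the spectrum fills the interval and is purely absolutely continuous (see \cite{Si2}, \cite{DF}).

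\emph{Step 1: the induced equation.} To the $k$-th cell we attach two real parameters $b_k$ and $p_k$, of modulus at most $1/4$, to be chosen later. Put $q_k=\lambda^2(1+p_k)^{-1/2}$. On a short cell the potential takes the values $(w_k,-q_k)$. On a long cell $s$ it takes the values $(w_k,-h_k,-h'_k)$, where
$$
h_k=s\lambda,\qquad h_k'=(q_k+1)/h_k.
$$
The value $w_k$ at the well is specified below.

Let $U_k$ be the value of a solution of $Hu=Eu$ at the $k$-th well, where $|E|\le1$. Solving the equation between the wells $k$ and $k+1$, we find that $u$ equals $\alpha_k^+U_k+t_kU_{k+1}$ at the first intermediate site and $t_kU_k+\alpha_k^-U_{k+1}$ at the last one. For a short cell,
$$
t_k=\alpha_k^\pm=\frac1{q_k+E}.
$$
For a long cell,
$$
t_k=\frac1{q_k+E(h_k+h'_k)+E^2},\qquad
\alpha_k^+=(E+h_k')t_k,\qquad\alpha_k^-=(E+h_k)t_k.
$$
The equation at the wells is then
$$
t_kU_{k+1}+t_{k-1}U_{k-1}+(w_k+\alpha_k^++\alpha_{k-1}^-)U_k=EU_k.
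$$
Define
$$
w_k=\lambda^{-2}b_k-\alpha_k^+(0)-\alpha^-_{k-1}(0),
$$
where the argument is the energy, and put $E=\lambda^{-2}z$. The equation becomes
\begin{equation}\label{induced}
a_kU_{k+1}+a_{k-1}U_{k-1}+(b_k+r_k)U_k=zU_k,
\end{equation}
where $a_k=\lambda^2t_k$ and
$$
r_k=\lambda^2\bigl(\alpha_k^+(E)-\alpha_k^+(0)+\alpha_{k-1}^-(E)-\alpha_{k-1}^-(0)\bigr).
$$
Write $a_k^2=1+p_k+e_k$. The explicit formulas show that
\begin{equation}\label{small}
e_k=O(\lambda^{-2}),\qquad r_k=O(\lambda^{-2});
\end{equation}
for the second estimate note that $d\alpha_k^\pm/dE=O(\lambda^{-2})$. These functions are holomorphic, and the estimates are uniform, for complex $|z|\le8$, $|p_k|,|p_{k-1}|\le1/2$, and labels $s$ in a fixed complex neighborhood of $[1,2]$.

\emph{Step 2: a Riccati equation.} Let $\mathcal A$ be the Banach algebra of Laurent series $x=\sum_nx_n\zeta^n$ with real coefficients and norm $\|x\|=\sum_n2^{|n|}|x_n|$. We substitute $z=\zeta+\zeta^{-1}$, an element of norm $4$. By \eqref{small} and Cauchy's estimates, $e_k$ and $r_k$ become elements of $\mathcal A$ of norm $O(\lambda^{-2})$. They are Lipschitz functions of $p_k,p_{k-1}\in[-1/4,1/4]$ and of $\xi_k,\xi_{k-1}$, with Lipschitz constants $O(\lambda^{-2})$.

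In terms of $m_k=a_kU_{k+1}/U_k$, equation \eqref{induced} reads
$$
m_k+\frac{a_{k-1}^2}{m_{k-1}}+b_k+r_k=\zeta+\zeta^{-1}.
$$
We look for a solution $m_k=\zeta(1+x_k)$ with $x_k\in\mathcal A$ small. The equation is equivalent to
\begin{equation}\label{riccati}
\zeta x_k-\zeta^{-1}x_{k-1}+b_k+\zeta^{-1}p_{k-1}=N_k,
\end{equation}
where
$$
N_k=-r_k-\zeta^{-1}\,\frac{e_{k-1}+x_{k-1}(x_{k-1}-p_{k-1})}{1+x_{k-1}}.
$$
The unknowns are $Y_k=(x_k,b_k,p_k)$. We put $|Y_k|=\|x_k\|+|b_k|+|p_k|$.

\emph{Step 3: the linear problem.} Replace $N_k$ by a given bounded sequence $y_k=\sum_ny_{k,n}\zeta^n$ in $\mathcal A$, and define
$$
x_{k,n}=\begin{cases}
\phantom{-}\sum_{j\ge0}y_{k-j,\,n+1+2j},&n\ge0,\\[3pt]
-\sum_{j\ge0}y_{k+1+j,\,n-1-2j},&n<0.
\end{cases}
$$
Then $x_{k,n-1}-x_{k-1,n+1}=y_{k,n}$ for all $n\ne0,-1$. This is the equality of the coefficients of $\zeta^n$ in \eqref{riccati}. The two remaining coefficients are matched by setting
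$$
b_k=y_{k,0}-x_{k,-1}+x_{k-1,1},\qquad
p_{k-1}=y_{k,-1}-x_{k,-2}+x_{k-1,0}.
$$
We obtain a linear solution operator $Y=\mathcal Ry$ that commutes with the shift in $k$. It satisfies
$$
|Y_k|\le C_1\sum_{j\in\mathbb Z}4^{-|j|}\|y_{k+j}\|
$$
with an absolute constant $C_1$. So $\mathcal R$ is bounded both in the supremum norm and in the weighted norm $\sup_k2^{-|k|}|Y_k|$.

\emph{Step 4: the fixed point.} On the ball $\sup_k|Y_k|\le\eta\le1/4$ we have, with an absolute constant $C_2$,
$$
\|N_k(Y,\xi)\|\le C_2(\lambda^{-2}+\eta^2)
$$
and
$$
\|N_k(Y,\xi)-N_k(Y',\xi')\|\le C_2(\lambda^{-2}+\eta)\sum_{i=k-1}^k\bigl(|Y_i-Y_i'|+d(\xi_i,\xi_i')\bigr).
$$
Choose $\eta$ small and then $\lambda$ large. The map $Y\mapsto\mathcal RN(Y,\xi)$ then preserves the ball and contracts both norms by a factor of $1/2$. Its unique fixed point $Y(\xi)$ solves \eqref{riccati} and defines $V_\xi$.

Uniqueness gives (1). Property (2) follows from the formulas of Step 1, since $w_k=O(\lambda^{-1})$. The contraction in the weighted norm gives
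$$
\sup_k2^{-|k|}|Y_k(\xi)-Y_k(\xi')|\le C\sup_k2^{-|k|}d(\xi_k,\xi_k'),
$$
which implies (3).

\emph{Step 5: bounded solutions.} Put $\zeta=e^{i\vartheta}$ with $0<\vartheta<\pi$. The coefficients of \eqref{induced} are now real, and $U_0=1$, $U_{k+1}=m_kU_k/a_k$ defines a solution. Its Wronskian
$$
a_k\im\bigl(U_{k+1}\overline{U_k}\bigr)=|U_k|^2\im m_k
$$
does not depend on $k$. The coefficients $x_{k,n}$ are real, and $|\sin(n+1)\vartheta|\le2^{|n|}\sin\vartheta$. Therefore
$$
|\im m_k-\sin\vartheta|\le\|x_k\|\sin\vartheta\le\tfrac14\sin\vartheta .
$$
It follows that $3/5\le|U_k|^2\le5/3$ for all $k$. The corresponding solution $u$ of $Hu=Eu$ is thus bounded, uniformly in $\xi$ and $\vartheta$. Moreover,
$$
\im\bigl(u(1)\overline{u(0)}\bigr)=\lambda^{-2}\im m_0\ge\tfrac34\lambda^{-2}\sin\vartheta.
$$
So $u$ and $\bar u$ form a bounded fundamental system whose determinant has modulus at least $\lambda^{-2}\sin\vartheta$. This proves (4).
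\end{proof}

To apply the theorem to an invertible map $T$, we need a set $W$ that every orbit visits in both time directions with gaps $2$ or $3$, and a function $s:W\to[1,2]$. The visits to $W$ cut each orbit into cells, and we label a long cell by the value of $s$ at its first point. By (1), the resulting potential has the form $v(T^nx)$ for a bounded function $v$. If $s$ is injective, then by (2) this potential determines $x$ whenever the orbit contains a long cell.

\begin{theorem}\label{universal}
Let $T$ be an invertible, aperiodic, ergodic transformation of a Lebesgue probability space. There is a bounded measurable function $v$ such that $x\mapsto(v(T^nx))_{n\in\mathbb Z}$ is injective mod $0$ and, for almost every $x$, the spectrum of $H_x$ contains $J$ and is purely absolutely continuous in its interior.
\end{theorem}

\begin{proof}
By Alpern's multiple Rokhlin tower theorem \cite{Al}, there is a set $W$ whose return time takes only the values $2$ and $3$, each with positive probability. Take any measurable injection $s:W\to[1,2]$. By ergodicity, almost every orbit contains a long cell.
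\end{proof}

\begin{theorem}\label{sft}
Let $(X,T)$ be an infinite irreducible subshift of finite type without fixed points. There is a H\"older function $v$ such that, for every $x$, the spectrum of $H_x$ contains $J$ and is purely absolutely continuous in its interior. For every fully supported ergodic measure, the map $x\mapsto(v(T^nx))_{n\in\mathbb Z}$ is injective mod $0$.
\end{theorem}

\begin{proof}
Since there are no fixed points, $X$ has a finite clopen partition $D_1,\dots,D_m$ with $TD_i\cap D_i=\emptyset$. Near a non-periodic point choose a nonempty clopen set $D$ such that $D,TD,\dots,T^4D$ are disjoint. Put $W_0=D\cup T^3D$ and
$$
W_i=W_{i-1}\cup\bigl(D_i\setminus(TW_{i-1}\cup T^{-1}W_{i-1})\bigr),\qquad W=W_m.
$$
Then $W$ is clopen, $W\cap TW=\emptyset$ and $X=W\cup TW\cup T^{-1}W$. So the gaps between visits to $W$ are $2$ or $3$, and every visit to $D$ begins a long cell. Take a H\"older injection $s:X\to[1,2]$. The function $v$ is H\"older by (3). For a fully supported ergodic measure, almost every orbit visits $D$.
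\end{proof}

Together with \cite{ADZ}, this gives an exact criterion. Let an infinite irreducible subshift of finite type carry a fully supported ergodic measure with local product structure. Then it has a non-periodic H\"older potential with absolutely continuous spectrum if and only if it has no fixed point.

{\bf Remark 2.} The simplest example is the tower with $S=\{2,3\}$, $\tau(a)=a$ and a Bernoulli measure $\nu$, with the label $s=1$ on all long cells. This tower is a mixing Markov chain with five states, and $v$ is H\"older. So the potential is isomorphic to a Bernoulli shift and has exponentially decaying correlations.

The periodic potential made of short cells takes its values in $[-1,1]\cup(-\infty,-\lambda^2/2]$. The one made of long cells takes its values in $[-2\lambda,1]$. Hence all common bands lie in $[-3,3]$. By Theorem~\ref{band}, $L$ is positive on $\Sigma\setminus[-3,3]$ outside a discrete set. This part of $\Sigma$ is nonempty by (2), and it has no isolated points. Thus a band of extended states coexists with spectrum where the exponent is positive. The proposal of Izrailev and Krokhin \cite{IK} for such coexistence relies on long-range correlations.

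{\bf Remark 3.} There is no conflict with Proposition~\ref{kotani}. The values of $V_\xi$ on a half-line do determine $\xi$, because the corrections $b_k$ and $p_k$ carry exponentially small traces of all other cells. Theorem~\ref{discrete}(b) shows that this two-sided dependence cannot be avoided.

\section{Potentials Generated by Smooth Maps}\label{smooth}

Let $f$ be an interval map with an inducing scheme $\{S,\tau\}$ in the sense of Pesin and Senti \cite{PS}. Thus the induced map is coded, through a map $h$, by the full shift on $S^{\mathbb N}$. Let $\mu$ be the lift of a Gibbs measure on $S^{\mathbb N}$ with integrable inducing time. The equilibrium measures constructed in \cite{PS} are of this form. We assume that for some $C>0$ and $0<\theta<1$,
\begin{equation}\label{shrink}
\operatorname{diam}f^j\bigl(h[a_0\dots a_n]\bigr)\le C\theta^n
\qquad\text{for }0\le j<\tau(a_0).
\end{equation}
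This holds if the induced map is uniformly expanding and the maps $f^{\tau(a)-j}|f^j(a)$, $a\in S$, have uniformly bounded distortion. A standard example is the absolutely continuous invariant measure of a Collet--Eckmann unimodal map with negative Schwarzian derivative (see \cite{BLS}), where the distortion bound is the Koebe principle.

\begin{theorem}
In this setting, let $\varphi$ be a H\"older function. Then either the sequence $\varphi(f^nx)$ is periodic for $\mu$-almost every $x$, or $L(E)>0$ outside a discrete set of energies.
\end{theorem}

\begin{proof}
By the Gibbs property, the ratios $\nu[ww']/(\nu[w]\,\nu[w'])$ are bounded above and below. So the natural extension of the Gibbs measure satisfies (T1). Condition (T2) is assumed. The function $v(\omega,j)=\varphi(f^jh(\omega^+))$ is one-sided and satisfies (T3) by \eqref{shrink}. Apply Theorem~\ref{discrete}(b).
\end{proof}

\begin{theorem}
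Let $f$ be a $C^{1+\alpha}$ diffeomorphism of a closed manifold. Let $\mu$ be an ergodic hyperbolic equilibrium measure of a H\"older function, homoclinically related to a hyperbolic fixed point. If $\varphi$ is H\"older and not constant on the support of $\mu$, then $L(E)>0$ outside a discrete set of energies for the potential $\varphi(f^nx)$.
\end{theorem}

\begin{proof}
Buzzi, Crovisier and Sarig \cite[Section 3]{BCS}, building on \cite{Sa2} and \cite{BO}, construct an irreducible countable Markov shift with a H\"older factor map into the manifold. Under this map $\mu$ lifts to an equilibrium measure of a H\"older function, and the fixed point lifts to a periodic orbit. The lifted measure is fully supported and has local product structure \cite{Sa1}.

Choose a vertex on that periodic orbit. Let $S$ be the set of first return loops at this vertex and let $\tau$ be their length. Then (T1) holds, (T2) is Kac's formula, and (T3) follows from the H\"older continuity of $\varphi$ and of the factor map. The periodic orbit gives a word with constant potential, so Theorem~\ref{discrete}(a) applies.
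\end{proof}

\end{document}
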